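\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage[parfill]{parskip}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dist}{dist}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}

\title{A deterministic metric for the spread of infection\\ among Poisson random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Place a Poisson point process of particles on an infinite graph, let them perform independent random walks, and let an infection pass between particles that meet. We consider any graph of polynomial volume growth with uniformly elliptic conductances, and any positive density. We prove that the time needed to reach a vertex at distance $n$ is given, up to an error $\sqrt n(\log n)^C$, by a deterministic metric comparable to the graph distance. In particular, the infection is ballistic even where the walks are subdiffusive. We deduce a shape theorem for ergodic random conductances and for supercritical percolation clusters, and an error term $\sqrt t(\log t)^C$ in the shape theorem of Kesten and Sidoravicius on $\ZZ^d$. These results extend to the remanent model, in which visited sites stay infectious and infected particles move faster than healthy ones. The proofs need neither a Harnack inequality nor a multi-scale tessellation.
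\end{abstract}

\section{Introduction}

Let $G$ be an infinite connected graph. Scatter particles over its vertices according to a Poisson point process, and let them move as independent continuous time random walks in equilibrium. As in \cite{GS1}, we call this system \emph{Poisson random walks}. Add one infected particle, and declare that a healthy particle becomes infected when it meets an infected one.

For $G=\ZZ^d$, Kesten and Sidoravicius proved that the infected region grows linearly \cite{KS05} and that, rescaled by time, it converges to a deterministic convex set \cite{KS08}. Two features make this much harder than first passage percolation. First, particles are conserved, so regions of low density are long-lived and the environment mixes slowly. Second, the environment changes in time. The second leg of a journey starts at a random time that is correlated with what it will encounter, and Kingman's theorem does not apply. Both \cite{KS05} and \cite{KS08} are long, and both depend on multi-scale estimates.

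Gracar and Stauffer \cite{GS1} turned the multi-scale analysis into a general tool, a Lipschitz surface of space-time cells on which a likely increasing event holds. In \cite{GS2} they used it to prove that the infection has positive speed among i.i.d.\ uniformly elliptic conductances on $\ZZ^d$. Drewitz, Gallo and Gracar \cite{DGG} adapted the tool to Sierpi\'nski graphs, where it gives survival of an infection with recovery. These arguments need a regular tessellation of the graph and a local mixing property derived from the parabolic Harnack inequality. To our knowledge, three basic questions have remained open. Does linear growth persist without such regularity, for example on a percolation cluster? Is there a limit shape in an inhomogeneous medium? How large are the fluctuations, even on $\ZZ^d$ with $d\ge2$?

We address all three with one theorem, whose only geometric hypothesis is a polynomial upper bound on the volume of balls. It says that passage times agree with a deterministic metric, comparable to the graph distance, up to a diffusive error with logarithmic corrections. The theorem also covers the remanent model of B\'erard and Ram\'irez \cite{BR}, in which the two types of particles jump at different rates and for which a law of large numbers was known only on $\ZZ$.

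Our argument reverses the usual order, in that concentration is proved before linear growth. We start from a crude estimate, which says that up to distance $n$ the infection has speed at least $(\log n)^{-C}$. Even this is enough to outrun any single particle. As a result, the particles that have been near the infection stop mattering after a polylogarithmic time, and the expected remaining passage time is essentially a function of the visited set alone. A martingale argument then gives concentration. Concentration implies that the mean passage time satisfies the triangle inequality up to a sublinear error. Linear growth and the shape theorem both follow from that inequality.

Several ingredients have precedents. Exploring a Poisson process of trajectories along a front that outruns the particles is the method of Dauvergne and Sly \cite{DS}, and a related separation of front and particles underlies the renewal structure of \cite{BR}. The martingale method for passage times is due to Kesten \cite{K93}. Filtrations generated by the reachable set were used in \cite{ACS} and by Cooperman \cite{Co} for media with finite range of dependence. Our rate of convergence on $\ZZ^d$ uses a halving argument that goes back to Burago \cite{Bu} and also appears in \cite{Co}. For i.i.d.\ first passage percolation on graphs of polynomial growth, concentration around a deterministic metric is due to Benjamini and Tessera \cite{BT}. The new ingredients here are the crude estimate on arbitrary graphs of polynomial growth (Section~\ref{s:cone}) and the comparison that gives bounded martingale increments in a conservative, time-dependent medium (Section~\ref{s:mart}).

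\section{Setting and statement of the results}\label{s:setting}

{\bf Poisson random walks.}
Let $G=(V,E)$ be infinite and connected, with graph distance $\dist$, balls $B(x,r)$, and symmetric conductances $\mu_{x,y}$. We assume that there are constants $C_M$, $C_V$ and an integer $D$ such that
\begin{equation}\label{eq:ass}
\mu_{x,y}\in[C_M^{-1},C_M]\ \text{ for all }(x,y)\in E,\qquad |B(x,r)|\le C_Vr^D\ \text{ for all }x\in V,\ r\ge1.
\end{equation}
Put $\mu_x=\sum_{y\sim x}\mu_{x,y}$. The degrees are bounded, so $\mu_x$ is bounded above and below. The random walk jumps from $x$ to $y$ at rate $\mu_{x,y}/\mu_x$. We write $P_t(x,y)$ for its transition probabilities and $p_t(x,y)=P_t(x,y)/\mu_y$ for its heat kernel. Fix $\lambda>0$. At time $0$, the vertices carry independent Poisson numbers of healthy particles with means $\lambda\mu_x$, and these perform independent random walks.

{\bf The infection.}
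At time $0$ we add an infected particle at a vertex $x$. We treat two models together.
\begin{itemize}
\item In the \emph{standard model} \cite{KS05,KS08,GS2}, a particle is infected as soon as it shares a vertex with an infected particle. All particles jump at rate $1$, and we set $a=1$.
\item In the \emph{remanent model} \cite{BR}, a particle is infected as soon as it is at a vertex that an infected particle has visited. Healthy particles jump at rate $1$ and infected ones at a rate $a\ge1$.
\end{itemize}
Let $T(x,y)$ be the first time an infected particle is at $y$, and let $I_t=\{y:T(x,y)\le t\}$.

{\bf Results.}
Throughout, $c$ and $C$ are positive constants that may change from line to line. Except when we average over random conductances, they depend only on $C_M,C_V,D,\lambda$ and $a$.

\begin{thrm}\label{t:metric}
Assume \eqref{eq:ass}, let $\lambda>0$, and consider either model. There is a deterministic function $\rho:V\times V\to[0,\infty)$, depending measurably on $(G,\mu)$ and preserved by isomorphisms of weighted graphs, with the following properties.
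\begin{enumerate}
\item It satisfies the triangle inequality, and $c\dist\le\rho\le C\dist$. In the standard model it is symmetric, and hence a metric.
\item If $n=\dist(x,y)\ge1$ and $u\ge C(\log(n+2))^C$, then
\[
\PP\big[\,|T(x,y)-\rho(x,y)|\ge u\sqrt n\,\big]\le\exp\{-u^c\}.
\]
\item For each $x$, almost surely for all large $t$,
\[
\big\{y:\rho(x,y)\le t-\sqrt t(\log t)^C\big\}\subseteq I_t\subseteq\big\{y:\rho(x,y)\le t+\sqrt t(\log t)^C\big\},
\]
and every particle located in the first set at time $t$ is infected.
\end{enumerate}
\end{thrm}

In particular, $B(x,ct)\subseteq I_t\subseteq B(x,Ct)$ for all large $t$. This applies to the Sierpi\'nski graphs of \cite{DGG} and to every infinite connected subgraph of $\ZZ^d$, with its intrinsic distance. For random subgraphs we obtain a shape theorem.

\begin{thrm}\label{t:shape}
Let the conductances on the nearest neighbor edges of $\ZZ^d$ be random. Assume that either
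\begin{enumerate}
\item[(a)] they are stationary and ergodic, with values in $[C_M^{-1},C_M]$; or
\item[(b)] $d\ge2$, they are i.i.d.\ with values in $\{0\}\cup[C_M^{-1},C_M]$, and the edges of positive conductance form a supercritical bond percolation.
\end{enumerate}
Let $\cC$ be the infinite cluster of edges of positive conductance. For either model on $\cC$ and every $\lambda>0$, there is a deterministic compact convex set $\cB\subset\RR^d$, with $0$ in its interior, such that the following holds. For almost every environment with $0\in\cC$ and every $\epsilon\in(0,1)$, the infection started at $0$ satisfies, almost surely for all large $t$,
\[
(1-\epsilon)t\cB\cap\cC\subseteq I_t\subseteq(1+\epsilon)t\cB,
\]
and every particle in $(1-\epsilon)t\cB$ at time $t$ is infected.
\end{thrm}

On the homogeneous lattice the convergence is quantitative.

\begin{thrm}\label{t:rate}
Let $G=\ZZ^d$, $d\ge1$, with unit conductances. For either model and every $\lambda>0$ there is a norm $g$ on $\RR^d$ such that
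\[
0\le\rho(0,x)-g(x)\le C\sqrt{\|x\|}\,(\log(\|x\|+2))^C\qquad\text{for all }x\in\ZZ^d,
\]
where $\|\cdot\|$ is the $\ell^1$ norm. Consequently, with $\cB=\{g\le1\}$, the infection started at $0$ satisfies, almost surely for all large $t$,
\[
\big(t-\sqrt t(\log t)^C\big)\cB\cap\ZZ^d\subseteq I_t\subseteq\big(t+\sqrt t(\log t)^C\big)\cB.
\]
\end{thrm}

\begin{remark}
On $\ZZ$ the front satisfies a central limit theorem with positive variance \cite{BR}. So the exponent $1/2$ cannot be lowered in the generality of Theorems \ref{t:metric} and \ref{t:rate}. We do not expect it to be optimal on $\ZZ^d$ for $d\ge2$, and we have not tried to optimize the tail exponent $c$.
\end{remark}

\begin{remark}
We do not treat the standard infection rule with unequal jump rates. That model is not monotone. It grows linearly on $\ZZ^d$ by \cite{DS}, but our method does not give it a limit shape. We also do not treat recovery, to which the Lipschitz surface of \cite{GS1} does apply.
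\end{remark}

Here is the plan of the paper. Section~\ref{s:paths} expresses both models in terms of paths and records two basic estimates. Section~\ref{s:cone} proves the crude lower bound on the speed, and Section~\ref{s:mart} upgrades it to concentration. Theorem~\ref{t:metric} is proved in Section~\ref{s:metric}, and Theorems \ref{t:shape} and \ref{t:rate} in Section~\ref{s:lattice}. Standard facts are collected in the appendix.

\section{Infection paths}\label{s:paths}

Let $\nu$ be the measure on right-continuous trajectories $w:\RR\to V$ under which $w(0)$ has distribution $\mu$ and, given $w(0)$, the future and the past are independent random walks. It is invariant under time shifts and time reversal. From now on $\PP$ is the law of a Poisson point process $\Pi$ with intensity $\lambda\nu$, whose points we call particles. A point $(x,t)$ is \emph{occupied} if $w(t)=x$ for some $w\in\Pi$.

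We use the Mecke formula \cite[Chapter 4]{LP}. It says that the expectation of a sum over $k$-tuples of distinct particles is obtained by integrating the tuple against $(\lambda\nu)^{k}$ and letting the other particles form an independent copy of $\Pi$.

\begin{mydef}
A \emph{ride} on $w\in\Pi$, boarded at time $s$ and ending at time $s'\ge s$, is the map $t\mapsto w(s+a(t-s))$ on $[s,s']$. We call $s+a(t-s)$ the \emph{clock} of the particle. A \emph{rest} is a constant map on a time interval. An \emph{infection path} is a finite concatenation of rides in the standard model, and of rides and rests in the remanent model. Each piece must start at the space-time point where the previous one ends. We write $(x,s)\to(y,t)$ if some infection path leads from $(x,s)$ to $(y,t)$.
\end{mydef}

The relation $\to$ is transitive. It is convenient to let the infection leave its source at any time. Thus we put $\tau_s(x,x)=0$ and, for $x\ne y$,
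\[
\tau_s(x,y)=\inf\{t-s:\ (x,s')\to(y,t)\text{ for some }s'\ge s\},\qquad m(x,y)=\EE[\tau_s(x,y)].
\]
The law of $\tau_s(x,y)$ does not depend on $s$. In the standard model, time reversal gives $m(x,y)=m(y,x)$.

The first estimate is the path counting argument of \cite[Theorem 1]{KS05}, adapted to our setting. It shows in particular that only finitely many particles are involved up to any given time.

\begin{lemma}\label{l:speed}
For $x\in V$, $t>0$ and an integer $r\ge1$, the probability that some infection path within $[0,t]$ leads from $x$ to a vertex at distance at least $r$ is at most $(Ct/r)^r$.
\end{lemma}

\begin{proof}
We may assume that the path uses each particle in at most one ride. Indeed, if it rides $w$ twice, extend the first ride until the clock reaches its value at the end of the second. This takes no longer than the original route, and exactly as long if $a=1$. A rest makes up the difference.

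Consider the first $r$ jumps of the path. There are at most $C^r$ choices for the edges crossed, and at most $2^r$ ways to group the jumps into consecutive blocks made by the same particle. Let the $i$-th jump happen at time $t_i$, when the clock of its particle reads $v_i$. Put $t_0'=0$ and
\[
t_i'=t_{i-1}'+\begin{cases}(v_i-t'_{i-1})/a,&\text{if jump $i$ starts a block},\\ (v_i-v_{i-1})/a,&\text{otherwise}.\end{cases}
\]
If jump $i$ starts a block, its ride was boarded at a time $s\in[t_{i-1},v_i]$ (with $t_0=0$), and $t_i=s+(v_i-s)/a$ is nondecreasing in $s$. By induction, $t'_{i-1}\le t_i'\le t_i\le t$ for all $i$. The map $v\mapsto t'$ is linear with determinant $a^{-r}$, so $v$ lies in a fixed set of volume $(at)^r/r!$.

Under $\nu$, the intensity of making prescribed jumps at prescribed times is at most $C_M$. By the Mecke formula, the expected number of choices of distinct particles and of $v$ is therefore at most $C^r(at)^r/r!$.
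\end{proof}

\begin{lemma}\label{l:palm}
Let $\PP^x$ be the law of $\Pi$ with one more particle, at $x$ at time $0$. Under $\PP^x$, the infection can be realized so that $T(x,y)=\inf\{t:(x,0)\to(y,t)\}$. Moreover, for every event $A$,
\[
\PP^x[A]\le C\,\PP\big[A\cap\{(x,0)\text{ is occupied}\}\big]^{1/2}.
\]
\end{lemma}

\begin{proof}
Let a particle $w$ that is infected at time $u$ be located at $w(u+a(t-u))$ at times $t\ge u$. By the strong Markov property this gives the correct jump rates. Tracing back who infected whom shows that $(x,0)\to(y,T(x,y))$.

Conversely, suppose that a path boards $w$ at time $s$, at a point where any particle present is infected. Then $w$ has been infected at some time $u\le s$. So it arrives at $w(s+a(t-s))$ at time $t-(s-u)(1-1/a)\le t$, with equality in the standard model. Induction over the pieces of the path gives the formula for $T$.

By the Mecke formula, $\PP^x$ has density $\eta/(\lambda\mu_x)$ with respect to $\PP$, where $\eta$ is the number of particles at $(x,0)$. The last claim follows from the Cauchy--Schwarz inequality.
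\end{proof}

The second estimate says that any space-time curve meets many particles.

\begin{lemma}\label{l:cap}
Let $t_1<\dots<t_J$ be integers and let $z_1,\dots,z_J\in V$. For each $j$, let $E_j$ be an event that depends on a trajectory from time $t_j$ on, and has probability at least $p$ for the walk started from $z_j$ at time $t_j$. Then
\[
\nu\big(w(t_j)=z_j\text{ and }w\in E_j\text{ for some }j\big)\ge cp\sqrt J.
\]
\end{lemma}

\begin{proof}
Let $F_j$ be the set of $w$ for which $j$ is the first index with $w(t_j)=z_j$. By the Markov property and Lemma~\ref{l:rw}(1),
\[
cJ\le\sum_i\mu_{z_i}=\sum_j\nu(F_j)\sum_{i\ge j}P_{t_i-t_j}(z_j,z_i)\le C\sqrt J\sum_j\nu(F_j).
\]
The Markov property also gives $\nu(F_j\cap E_j)\ge p\,\nu(F_j)$.
\end{proof}

\section{Connectivity inside slow cones}\label{s:cone}

This section collects all that we need to know about the environment. It involves a large parameter $\ell$, which will typically be a power of $\log n$. We write $H=\exp\{\ell^\kappa\}$, where $\kappa\in(0,1)$ is a small constant depending only on $D$.

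\begin{mydef}
For $o\in V$, let $\cG(o,\ell)$ be the event that the following hold for all $x,y\in B(o,H)$ and $-H\le s\le t\le H$.
\begin{itemize}
\item[(G1)] If $(x,s)$ and $(y,t)$ are occupied and $t-s\ge\ell(1+\dist(x,y))$, then $(x,s)\to(y,t)$.
\item[(G2)] The vertex $x$ is occupied at some time in $[s,s+\ell]$.
\item[(G3)] If $(x,s)\to(z,t)$ for some $z\in V$, then $\dist(x,z)\le\ell(1+t-s)$.
\item[(G4)] If $w\in\Pi$ and $w(s)=x$, then $\dist(x,w(t))\le\ell\sqrt{1+t-s}$.
\end{itemize}
\end{mydef}

\begin{prop}\label{p:good}
If $\kappa$ is small enough, then $\PP[\cG(o,\ell)]\ge1-H^{-10}$ for all $o\in V$ and all $\ell\ge C$.
\end{prop}

Only (G1) requires work. It suffices to prove it for the standard model, since a ride at speed $1$ can be replaced by a ride at speed $a$ followed by a rest. So in the next two subsections all paths are those of the standard model.

On a general graph, a walk from $x$ may choose one of many branches and never come back, and no local mixing is available. Instead we build, for each $x$, one infection path that keeps returning to vertices which a walk from $x$ reaches with polynomially small probability. Other particles then carry the infection between these paths. Let $\beta$ be a large integer.

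\subsection{Cores and anchor paths}

\begin{lemma}\label{l:core}
For every $x$ there is a finite nonempty set $Y_x$, the \emph{core} of $x$, such that
\[
p_{\beta^2}(x,z)\ge\beta^{-2D-1}\quad\text{and}\quad P_\beta(z,Y_x)\ge\tfrac1{16}\qquad\text{for all }z\in Y_x.
\]
\end{lemma}

\begin{proof}
We work in $\ell^2(\mu)$. Let $t=\beta^2$ and $h=p_t(x,\cdot)$. By Lemma~\ref{l:rw}(2), $\|h\|_2^2=p_{2t}(x,x)\ge c\beta^{-2D}$. The function $s\mapsto p_s(x,x)$ is log-convex by the spectral theorem, so
\[
\frac{\langle h,P_\beta h\rangle}{\|h\|_2^2}=\frac{p_{2t+\beta}(x,x)}{p_{2t}(x,x)}\ge\Big(\frac{p_{2t}(x,x)}{p_0(x,x)}\Big)^{\beta/2t}\ge(c\beta^{-2D})^{1/2\beta},
\]
which tends to $1$ as $\beta\to\infty$. Let $U=\{h\ge\beta^{-2D-1}\}$ and $f=h\mathbf 1_U$. Since $\sum_zh(z)\mu_z=1$, the set $U$ is finite and $\|h-f\|_2^2\le\beta^{-2D-1}\le C\beta^{-1}\|h\|_2^2$. Hence $\langle f,P_\beta f\rangle>\frac12\|f\|_2^2$ for large $\beta$.

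Suppose that no subset of $U$ is as required. Removing one vertex at a time, we can list $U$ as $z_1,\dots,z_k$ so that $P_\beta(z_i,\{z_i,\dots,z_k\})<\frac1{16}$ for all $i$. The matrix $q_{ij}=\mu_{z_i}P_\beta(z_i,z_j)$ is symmetric, so
\[
\langle f,P_\beta f\rangle\le2\sum_{i\le j}q_{ij}f(z_i)f(z_j)\le2\Big(\sum_{i\le j}q_{ij}f(z_i)^2\Big)^{1/2}\Big(\sum_{i\le j}q_{ij}f(z_j)^2\Big)^{1/2}\le\tfrac12\|f\|_2^2.
\]
This is a contradiction.
\end{proof}

The first property of $Y_x$ gives $\mu(Y_x)\le\beta^{2D+1}$. The second, with Lemma~\ref{l:rw}(1), gives $\mu(Y_x)\ge c\sqrt\beta$. Put $K=6D+3$. If $\dist(x,y)\le1$, $z\in Y_x\cup\{x\}$ and $z'\in Y_y$, then Lemma~\ref{l:rw}(2) shows that
\begin{equation}\label{eq:close}
P_{3\beta^2}(z,z')\ge P_{\beta^2}(z,x)\,P_1(x,y)\,P_{\beta^2-1}(y,y)\,P_{\beta^2}(y,z')\ge\beta^{-K}.
\end{equation}

Split $\Pi$ into independent Poisson point processes $\Pi_1$ and $\Pi_2$, each of intensity $\lambda\nu/2$.

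\begin{lemma}\label{l:anchor}
Fix $x\in V$. With probability at least $1-CH\beta^{2D+1}e^{-c\sqrt\beta}$, there is an infection path $\Gamma_x$ on $[-2H,2H]$ that uses only particles of $\Pi_1$ and satisfies $\Gamma_x(t)\in Y_x$ whenever $t\in\beta\ZZ$.
\end{lemma}

\begin{proof}
Call a trajectory $w$ \emph{$i$-steady} if $w(i\beta)\in Y_x$ and
\[
P_{(i+1)\beta-s}(w(s),Y_x)\ge\tfrac1{32}\qquad\text{for all integers }s\in[i\beta,(i+1)\beta].
\]
For a walk started in $Y_x$ at time $i\beta$, the left side is a martingale in $s$ with values in $[0,1]$ and initial value at least $\frac1{16}$. By optional stopping, this walk is $i$-steady with probability at least $\frac1{32}$.

Let $w$ be $i$-steady. A \emph{successor} of $w$ is an $(i+1)$-steady particle of $\Pi_1$ that meets $w$ at an integer time $s\in(i\beta,(i+1)\beta]$. A walk started from $w(s)$ at time $s$ is $(i+1)$-steady with probability at least $2^{-10}$. By Lemma~\ref{l:cap} and the Mecke formula, the expected number of $i$-steady particles of $\Pi_1$ without a successor is at most $\lambda\mu(Y_x)e^{-c\sqrt\beta}$. Also, for each $i$, the number of $i$-steady particles of $\Pi_1$ is Poisson with mean at least $c\mu(Y_x)\ge c\sqrt\beta$.

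So, with the stated probability, there are particles $w_i$, for $|i|\le\lceil2H/\beta\rceil$, such that $w_i$ is $i$-steady and $w_{i+1}$ is a successor of $w_i$. Switch from $w_i$ to $w_{i+1}$ when they meet in $(i\beta,(i+1)\beta]$. The resulting path is at $w_i(i\beta)\in Y_x$ at time $i\beta$.
\end{proof}

We choose $\Gamma_x$ as a measurable function of $\Pi_1$ and call it the \emph{anchor path} of $x$.

\subsection{Linking the anchor paths}

Let $J=\beta^{2K+2}$ and $L=2\beta^{2K+3}$. From now on $\beta$ is the largest integer with $10L^2\le\ell$, and $\kappa=1/(8K+13)$.

\begin{lemma}\label{l:link}
With probability at least $1-H^Ce^{-c\sqrt\beta}$, the path $\Gamma_x$ exists for all $x\in B(o,3H)$, and the following hold for all $s\in\beta\ZZ\cap[-H,H]$.
\begin{enumerate}
\item If $x,y\in B(o,3H)$ are neighbors, then $(\Gamma_x(s),s)\to(\Gamma_y(s+L),s+L)$.
\item If $w\in\Pi$ visits $x\in B(o,H)$ during $[s-\beta,s]$, then $(w(s),s)\to(\Gamma_{x'}(s+L),s+L)$ for some $x'\in B(x,3L)$.
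\item If $w\in\Pi$ visits $x\in B(o,H)$ during $[s,s+\beta]$, then $(\Gamma_{x'}(s-L),s-L)\to(w(s),s)$ for some $x'\in B(x,3L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence follows from Lemma~\ref{l:anchor} and a union bound. Condition on $\Pi_1$, and let $t_j=s+j\beta$ for $1\le j\le J$. Suppose that we are given vertices $x_j,y_j\in B(o,3H)$ with $\dist(x_j,y_j)\le1$, and $z_j\in Y_{x_j}\cup\{x_j\}$. By \eqref{eq:close} and Lemma~\ref{l:cap}, outside an event of probability
\begin{equation}\label{eq:mess}
\exp\{-c\beta^{-K}\sqrt J\}=e^{-c\beta},
\end{equation}
there are $j$ and $w'\in\Pi_2$ with $w'(t_j)=z_j$ and $w'(t_j+3\beta^2)=\Gamma_{y_j}(t_j+3\beta^2)$. Since $t_j+3\beta^2\le s+L$, this gives $(z_j,t_j)\to(\Gamma_{y_j}(s+L),s+L)$.

For item 1, take $x_j=x$, $y_j=y$ and $z_j=\Gamma_x(t_j)$.

For item 2, the trajectories that visit $x$ during $[s-\beta,s]$ have $\nu$-measure at most $(1+\beta)\mu_x$. Between its first such visit and time $s+L$, a trajectory makes more than $3L$ jumps with probability at most $e^{-cL}$. If $w$ makes at most $3L$ jumps, apply \eqref{eq:mess} with $x_j=y_j=z_j=w(t_j)$. This is legitimate for $w\in\Pi_1$ because we conditioned on $\Pi_1$, and for $w\in\Pi_2$ by the Mecke formula. So, on the event that the anchor paths exist, the expected number of particles violating item 2 for given $x$ and $s$ is at most $C\beta e^{-c\beta}$.

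Item 3 is item 2 with time reversed. The proof is the same, because $\nu$ is reversible and we only used that $\Gamma_y$ is in $Y_y$ at multiples of $\beta$. A union bound over $x,y,s$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:good}}

\begin{proof}
Assume the conclusions of Lemma~\ref{l:link}, and let $(x,s)$ and $(y,t)$ be as in (G1). Round $s$ up to $s'\in\beta\ZZ$ and $t$ down to $t'\in\beta\ZZ$. By items 2 and 3, there are $x'\in B(x,3L)$ and $y'\in B(y,3L)$ with
\[
(x,s)\to(\Gamma_{x'}(s'+L),s'+L)\qquad\text{and}\qquad(\Gamma_{y'}(t'-L),t'-L)\to(y,t).
\]
A geodesic from $x'$ to $y'$ has length at most $\dist(x,y)+6L$ and stays in $B(o,3H)$. Apply item 1 along it and then follow $\Gamma_{y'}$. There is enough time to do so, since
\[
2\beta+2L+L(\dist(x,y)+6L)\le10L^2(1+\dist(x,y))\le t-s.
\]
This proves (G1).

The other properties follow from union bounds over $H^C$ choices of a vertex and of integer times. For (G2), Lemma~\ref{l:cap} shows that a vertex is unoccupied at $\lfloor\ell\rfloor$ consecutive integer times with probability at most $e^{-c\sqrt\ell}$. For (G3), apply Lemma~\ref{l:speed} on the interval $[\lfloor s\rfloor,\lceil t\rceil]$, whose length is at most $2(1+t-s)$. This gives a probability of at most $e^{-c\ell}$. For (G4), the trajectories visiting $x$ during $[\lfloor s\rfloor,\lfloor s\rfloor+1]$ have measure at most $2\mu_x$. We restart them at the first such visit and apply Lemma~\ref{l:rw}(3) with $u=\ell/2$.

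Altogether $\PP[\cG(o,\ell)^c]\le H^Ce^{-c\sqrt\beta}$. Since $\sqrt\beta\ge c\,\ell^{1/(8K+12)}$, this is at most $H^{-10}$ for large $\ell$.
\end{proof}

\section{Martingale analysis of passage times}\label{s:mart}

We now turn Proposition~\ref{p:good} into a concentration estimate.

\begin{prop}\label{p:conc}
If $n\ge1$, $\dist(x,y)\le n$ and $u\ge C(\log(n+2))^C$, then
\[
\PP\big[\,|\tau_0(x,y)-m(x,y)|\ge u\sqrt n\,\big]\le\exp\{-u^c\}.
\]
\end{prop}

\subsection{High-level overview}

Let $A_k$ be the set visited up to time $k$, and reveal the particles that have been in the visited set so far. The remaining passage time depends on these particles, and the unrevealed ones are not in equilibrium. To remove both effects, we replace the source $A_k$ by a slowly expanding space-time cone over $A_k$.

The revealed particles are diffusive, so they never leave this cone, and the passage time from the cone does not depend on them. We may therefore resample them, which restores equilibrium. The true infection is slower than the one emitted by the cone, but faster than the one emitted by a slightly delayed copy of the cone. By stationarity in time, the two cones have the same mean passage time. This determines the conditional expectation of $\tau_0(x,y)$ up to the size of the delay.

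Throughout this section we fix $x\ne y$ and $n\ge\dist(x,y)$, and we take $\ell$ large with $n\le H^{1/2}$. We write $\tau=\tau_0(x,y)$, $\cG=\cG(x,\ell)$, and
\[
N=\lceil\ell(n+3)\rceil,\qquad R=3a\ell^3,\qquad\Delta=\ell(R+2).
\]
All the times, clocks and distances from $x$ that appear below are at most $\ell^Cn\le H$, so they lie in the range covered by $\cG$.

On $\cG$, the vertex $x$ is occupied at some time in $[0,\ell]$, and $y$ at some time in $[\ell(n+2),\ell(n+3)]$. By (G1), $\tau\le\ell(n+3)$. The same holds with any $\ell'\ge\ell$ in place of $\ell$, so
\begin{equation}\label{eq:trunc}
\EE[(\tau-N)_+]\le(n+3)\int_\ell^\infty e^{-10r^\kappa}\,dr\le1,\qquad\text{and hence}\quad m(x,y)\le N+1.
\end{equation}

\subsection{The exploration}

Say that $(z,t)$ is \emph{reached} if $(x,s)\to(z,t)$ for some $s\ge0$. Let $A_t$ consist of $x$ and all $z$ such that $(z,t')$ is reached for some $t'\le t$. These sets are finite by Lemma~\ref{l:speed}. For an integer $k\ge0$, define the set of trajectories
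\[
S_k=\{w:\ w(v)\in A_j\text{ for some integer }1\le j\le k\text{ and some }v\in[j-1,j]\}.
\]
Let $\cF_k$ be generated by $A_0,\dots,A_k$ and the restriction $\Pi|_{S_k}$. This is a filtration, and $\cF_0$ is trivial.

\begin{lemma}\label{l:stop}
The variable $\tau\wedge k$ is $\cF_k$-measurable. Let $\tilde\Pi$ be an independent copy of $\Pi$. Then $\Pi^{(k)}=\Pi|_{S_k^c}+\tilde\Pi|_{S_k}$ has the law of $\Pi$ and is independent of $\cF_k$.
\end{lemma}

\begin{proof}
Fix finite sets $U_1\subseteq\dots\subseteq U_k$, and let $S$ be defined like $S_k$ with $U_j$ in place of $A_j$. Let $A^\circ_j\subseteq A_j$ be the visited sets computed from $\Pi|_S$ alone. Suppose that $A_j=U_j$ for all $j\le k$, or that $A_j^\circ=U_j$ for all $j\le k$. In both cases $A_j^\circ\subseteq U_j$.

We claim that every infection path from $x$ within $[0,k]$ uses only particles of $S$. If not, let $w$ be the first particle outside $S$ that it uses, boarded at a time $v\in[j-1,j]$. Then $w(v)\in A_j^\circ\subseteq U_j$, so $w\in S$, a contradiction.

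Hence $A_j=A^\circ_j$ for $j\le k$. It follows that the event $\{A_j=U_j\text{ for all }j\le k\}$, and the value of $\tau\wedge k$ on it, are determined by $\Pi|_S$. They are therefore independent of $\Pi|_{S^c}$. Summing over the countably many choices of $U_1,\dots,U_k$ proves the lemma.
\end{proof}

On $\cG$ the visited sets grow at a controlled rate. Let $0\le j\le N$ and $z_0\in A_j$. Then some occupied point $(z_0,t_0)$ with $t_0\le j+\ell$ is reached. For $z_0=x$ this is (G2). Otherwise it is automatic in the standard model, and in the remanent model we rest at $z_0$ and use (G2). Now (G1) and (G2) give
\begin{align}
&\text{every occupied }(z,t)\text{ with }\dist(z,A_j)\le(t-j)/\ell-2\text{ is reached},\label{eq:F1}\\
&\text{every }z\text{ with }\dist(z,A_j)\le(t-j)/\ell-3\text{ belongs to }A_t.\label{eq:F2}
\end{align}
In the other direction, on $\cG$ and for $1\le k\le N$,
\begin{equation}\label{eq:F3}
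\dist(z,A_{k-1})\le4a\ell\qquad\text{for all }z\in A_k.
\end{equation}
Indeed, during $[k-1,k]$ a path moves by at most $\ell\sqrt{1+a}$ on the ride in progress at time $k-1$, by (G4). After that ride it moves by at most $2\ell$, by (G3).

\subsection{Passage times from cones}

For a finite set $A$ containing $x$ and a time $s$, define the cone
\[
\Lambda(A,s)=\{(z,t):\ t\ge s,\ \dist(z,A)\le R+(t-s)/\ell\}.
\]
Let $\sigma(A,s)$ be the infimum of $t-s$ over all $t$ such that $(y,t)$ belongs to $\Lambda(A,s)$ or is the end of an infection path starting in $\Lambda(A,s)$. Then $0\le\sigma(A,s)\le\ell n$, and $\sigma(A,s)=0$ if $y\in A$. By stationarity,
\[
W(A)=\EE[\sigma(A,s)]
\]
does not depend on $s$. Suppose that $A\subseteq A'$ and that every vertex of $A'$ is within distance $r$ of $A$. Then $\Lambda(A,s)\subseteq\Lambda(A',s)\subseteq\Lambda(A,s-r\ell)$, and so
\begin{equation}\label{eq:W}
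W(A)-r\ell\le W(A')\le W(A).
\end{equation}

The next lemma confines the revealed particles to the cones.

\begin{lemma}\label{l:confine}
Let $k\le N$, and assume that both $\Pi$ and $\Pi^{(k)}$ satisfy $\cG$. Let $w$ be a particle of either process with $w(v)\in A_j$, where $v\in[j-1,j]$ and $1\le j\le k$. Consider a ride on $w$ boarded at a time at least $v$. For $s\in\{k,k+\Delta\}$, this ride lies in $\Lambda(A_k,s)$ at each time $t\in[s,H/a]$ at which it is defined.
\end{lemma}

\begin{proof}
Put $\theta=t-j+1\ge1$. At time $t$ the clock of $w$ lies in $[v,v+a\theta]$. By (G4) and the inequality of arithmetic and geometric means, the distance from the ride to $w(v)$ is at most
\[
\ell\sqrt{2a\theta}\le\frac{\theta}{2\ell}+a\ell^3.
\]
By \eqref{eq:F2}, $A_k$ contains the ball of radius $\max\{0,\lfloor(k-j)/\ell-3\rfloor\}$ around $w(v)$. So the distance from the ride to $A_k$ is at most
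\[
\max\Big\{0,\ \frac{t-j+1}{2\ell}+a\ell^3-\frac{k-j}{\ell}+4\Big\}\le\frac{t-k}{2\ell}+a\ell^3+5.
\]
This is at most $R+(t-k)/\ell$, which settles the case $s=k$. For $s=k+\Delta$, the cone has radius $(t-k)/\ell-2$ at time $t$. This is also large enough, because $t-k\ge\Delta$ gives $(t-k)/(2\ell)\ge R/2\ge a\ell^3+7$.
\end{proof}

Write $\sigma^{(k)}(A,s)$ for $\sigma(A,s)$ computed from $\Pi^{(k)}$. The following comparison is the heart of the proof.

\begin{lemma}\label{l:sandwich}
Let $0\le k\le N$, and assume that both $\Pi$ and $\Pi^{(k)}$ satisfy $\cG$. Then
\[
\tau\wedge k+\sigma^{(k)}(A_k,k)\ \le\ \tau\ \le\ \tau\wedge k+\sigma^{(k)}(A_k,k+\Delta)+\Delta+\ell.
\]
\end{lemma}

\begin{proof}
If $y\in A_k$, then $\tau\le k$ and both passage times from cones vanish. So assume that $y\notin A_k$, in which case $\tau\wedge k=k$.

We first show that $\sigma^{(k)}(A_k,s)=\sigma(A_k,s)$ for $s\in\{k,k+\Delta\}$. Take a path of $\Pi$ from $\Lambda(A_k,s)$ to $(y,t)$, with $t\le s+\ell n$. If it uses particles of $S_k$, cut it at the end of its last ride on such a particle. By Lemma~\ref{l:confine}, this point lies in $\Lambda(A_k,s)$. So either $(y,t)\in\Lambda(A_k,s)$, or what remains is a path from the cone that uses only $\Pi|_{S_k^c}$. Thus $\sigma(A_k,s)$ is unchanged when the particles in $S_k$ are deleted. The same argument applies to $\Pi^{(k)}$, and the two processes agree on $S_k^c$.

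For the lower bound, take a path from $x$ to $y$ within $[0,N+1]$. It ends after time $k$. If it starts at a time at least $k$, it starts in $\Lambda(A_k,k)$. If it is resting at time $k$, it is in $\Lambda(A_k,k)$ at that time. Otherwise it is on a ride at time $k$, boarded at a time $v\in[j-1,j]$ with $1\le j\le k$, at a vertex of $A_j$. By Lemma~\ref{l:confine}, this ride ends in $\Lambda(A_k,k)$. In all cases the path arrives no earlier than $k+\sigma(A_k,k)$.

For the upper bound, let $\Lambda=\Lambda(A_k,k+\Delta)$. Its points $(z,t)$ satisfy $\dist(z,A_k)\le(t-k)/\ell-2$. If $(y,t)\in\Lambda$, then $y\in A_{t+\ell}$ by \eqref{eq:F2}. Suppose instead that $(y,t)\notin\Lambda$ and that a path leads from $\Lambda$ to $(y,t)$. Rests cannot leave $\Lambda$, so the path contains a ride, and its first ride is boarded at an occupied point of $\Lambda$. That point is reached, by \eqref{eq:F1}, and so $(y,t)$ is reached. Hence $\tau\le k+\Delta+\sigma(A_k,k+\Delta)+\ell$.
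\end{proof}

\subsection{Proof of Proposition \ref{p:conc}}

\begin{proof}
Let $X=\tau\wedge N$. For $0\le k\le N$ put
\[
M_k=\EE[X\mid\cF_k],\qquad Z_k=\tau\wedge k+W(A_k).
\]
Then $M_0=\EE[X]$ and $M_N=X$. Let $q_k$ be the conditional probability, given $\cF_k$, that $\Pi$ or $\Pi^{(k)}$ violates $\cG$, so that $\EE[q_k]\le2H^{-10}$. By Lemma~\ref{l:stop},
\[
\EE[\sigma^{(k)}(A_k,k)\mid\cF_k]=\EE[\sigma^{(k)}(A_k,k+\Delta)\mid\cF_k]=W(A_k).
\]
When both processes satisfy $\cG$, the inequalities of Lemma~\ref{l:sandwich} hold with $X=\tau$ in the middle. Otherwise they fail for $X$ by at most $2N$. Taking conditional expectations gives
\[
Z_k-2Nq_k\le M_k\le Z_k+\Delta+\ell+2Nq_k.
\]
By Markov's inequality, $2Nq_k\le1$ outside an event of probability $4NH^{-10}$. On $\cG$ we have $|Z_k-Z_{k-1}|\le1+4a\ell^2$, by \eqref{eq:F3} and \eqref{eq:W}. Therefore, for $1\le k\le N$,
\[
\PP\big[\,|M_k-M_{k-1}|>C\ell^4\,\big]\le9NH^{-10}.
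\]
We apply Lemma~\ref{l:azuma}. We have $N\le C\ell n$ and $N\le H$, the variables $X$ and $\tau$ agree on $\cG$, and $|\EE[X]-m(x,y)|\le1$ by \eqref{eq:trunc}. Hence
\[
\PP\big[\,|\tau-m(x,y)|\ge\ell^5\sqrt n\,\big]\le2e^{-c\ell}+18N^3H^{-10}+H^{-10}\le H^{-1}.
\]
Finally take $\ell=u^{1/5}$. The lower bound on $u$ ensures that $\ell$ is large and that $n\le H^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{t:metric}}\label{s:metric}

It remains to correct the mean $m$ so that it satisfies the triangle inequality exactly. Let
\[
\psi(r)=C_1\sqrt r\,\big(\log(r+e^{6C_1})\big)^{C_1},
\]
where $C_1$ is a large constant. The function $\psi(r)/r^{2/3}$ is decreasing, so
\begin{equation}\label{eq:psi}
\psi(\theta r)\ge\theta^{2/3}\psi(r)\qquad\text{for }\theta\in[0,1].
\end{equation}

\begin{lemma}\label{l:triangle}
If $\dist(x,y)+\dist(y,z)\le n$, then $m(x,z)\le m(x,y)+m(y,z)+\frac18\psi(n)$.
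\end{lemma}

\begin{proof}
We may assume that $x,y,z$ are distinct. Let $u=C(\log(n+2))^C$ with $C$ large, and put $\ell=u^{1/5}$ and $s=m(x,y)+u\sqrt n+\ell$. By Propositions \ref{p:good} and \ref{p:conc}, with positive probability $\cG(x,\ell)$ holds together with
\[
\tau_0(x,y)<s-\ell,\qquad\tau_s(y,z)<m(y,z)+u\sqrt n,\qquad\tau_0(x,z)>m(x,z)-u\sqrt n.
\]
The first path arrives at $y$ at least $\ell$ time units before the second leaves $y$. In the remanent model we join them by a rest. In the standard model we join them using (G1), which applies since all times are at most $H$ by \eqref{eq:trunc}. So $\tau_0(x,z)\le s+\tau_s(y,z)$, and hence $m(x,z)\le m(x,y)+m(y,z)+3u\sqrt n+\ell$. Now choose $C_1$ large.
\end{proof}

These errors are summable over dyadic scales, as in the lemma of de Bruijn and Erd\H os \cite{dBE}. We need the following version.

\begin{lemma}\label{l:chain}
Let $x_0,\dots,x_k\in V$, and put $r_i=\dist(x_{i-1},x_i)$ and $r=\sum_ir_i$. Then
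\[
m(x_0,x_k)+\psi(r)\le\sum_{i=1}^k\big(m(x_{i-1},x_i)+2\psi(r_i)\big).
\]
\end{lemma}

\begin{proof}
We use induction on $k$. The claim is clear if $k\le1$ or $r=0$. Otherwise choose $j$ so that $r_-=\sum_{i<j}r_i$ and $r_+=\sum_{i>j}r_i$ are both at most $r/2$. Two applications of Lemma~\ref{l:triangle} give
\[
m(x_0,x_k)\le m(x_0,x_{j-1})+m(x_{j-1},x_j)+m(x_j,x_k)+\tfrac14\psi(r).
\]
Apply the induction hypothesis to the first and third terms. It then suffices to show that
\[
\psi(r_-)+2\psi(r_j)+\psi(r_+)\ge\tfrac54\psi(r).
\]
By \eqref{eq:psi}, $\psi(r_\pm)\ge2^{1/3}(r_\pm/r)\psi(r)$ and $2\psi(r_j)\ge2^{1/3}(r_j/r)\psi(r)$. Since $2^{1/3}>\frac54$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:metric}]
Define
\[
\rho(x,y)=\inf\Big\{\sum_{i=1}^k\big(m(x_{i-1},x_i)+2\psi(\dist(x_{i-1},x_i))\big):\ k\ge1,\ x_0=x,\ x_k=y\Big\}.
\]
This function satisfies the triangle inequality and is symmetric whenever $m$ is. It inherits measurability and invariance under isomorphisms from $m$. By Lemma~\ref{l:chain},
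\begin{equation}\label{eq:rho}
m\le\rho\le m+2\psi(\dist).
\end{equation}
By \eqref{eq:trunc} with $n=1$, we have $m(x,y)\le C$ for neighbors $x,y$. Following a geodesic gives $\rho\le C\dist$. By Lemma~\ref{l:speed}, $\tau_0(x,y)\ge c\dist(x,y)$ with probability at least $\frac12$, so $\rho\ge m\ge c\dist$. This proves item 1.

For item 2, let $\ell=u^{1/5}$ and $T=\inf\{t:(x,0)\to(y,t)\}$. If $(x,0)$ is occupied and $\cG(x,\ell)$ holds, then (G1) gives
\[
\tau_0(x,y)\le T\le\ell+\tau_\ell(x,y).
\]
Combining this with Propositions \ref{p:good} and \ref{p:conc} and with \eqref{eq:rho}, we get
\[
\PP\big[(x,0)\text{ is occupied and }|T-\rho(x,y)|\ge3u\sqrt n\,\big]\le3\exp\{-u^c\}.
\]
Lemma~\ref{l:palm} now gives item 2, after adjusting the constants.

For item 3, apply item 2 with $u=(\log n)^{C'}$, where $C'$ is so large that $\exp\{-u^c\}\le n^{-D-2}$ for large $n$. By \eqref{eq:ass} and the Borel--Cantelli lemma, almost surely all $T(x,y)$ are finite and
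\[
|T(x,y)-\rho(x,y)|\le\sqrt{\dist(x,y)}\,(\log\dist(x,y))^{C'}
\]
for all but finitely many $y$. Since $\rho$ and $\dist$ are comparable, this gives both inclusions when $C>C'$. It even gives $T(x,y)\le t-\sqrt t$ for all $y$ in the first set, once $t$ is large.

In the remanent model, all particles at such a vertex $y$ are then infected. In the standard model, note that $\cG(x,(\log k)^{1/\kappa})$ has $H=k$, so it holds for all large integers $k$ by Proposition~\ref{p:good}, Lemma~\ref{l:palm} and the Borel--Cantelli lemma. Take $k=\lceil t^2\rceil$. If $(y,t)$ is occupied, then (G1) gives $(y,T(x,y))\to(y,t)$, so the particles there are infected.
\end{proof}

\section{Proof of Theorems \ref{t:shape} and \ref{t:rate}}\label{s:lattice}

Since $\rho$ is exactly subadditive and does not depend on time, the classical tools now apply.

\begin{proof}[Proof of Theorem \ref{t:shape}]
The cluster $\cC$ satisfies \eqref{eq:ass} with $D=d$ and $C_V=3^d$, so Theorem~\ref{t:metric} applies to it with deterministic constants. For $x\in\ZZ^d$, let $x^*$ be the vertex of $\cC$ closest to $x$, with ties broken by the lexicographic order of $x^*-x$. Put $\rho^*(x,y)=\rho(x^*,y^*)$. This family is stationary and satisfies the triangle inequality, and
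\[
c\|x^*-y^*\|\le\rho^*(x,y)\le C\dist(x^*,y^*).
\]
Moreover, $\rho^*(x,y)$ is integrable and, almost surely, for all large $n$ and all $x,y\in[-n,n]^d$,
\begin{equation}\label{eq:lip}
\|x^*-x\|\le\sqrt n,\qquad\rho^*(x,y)\le C\|x-y\|+C\sqrt n.
\end{equation}
These facts are trivial in case (a). In case (b) they follow from Lemma~\ref{l:chem} and the Borel--Cantelli lemma.

By Kingman's subadditive ergodic theorem \cite{Ki}, for each $x\in\ZZ^d$ the ratio $\rho^*(0,kx)/k$ converges almost surely and in $L^1$ to a limit $g(x)$. By \eqref{eq:lip}, the limit does not change when the environment is translated, so it is deterministic. The function $g$ is subadditive and satisfies $g(kx)=kg(x)$ and $c\|x\|\le g(x)\le C\|x\|$. It therefore extends to a convex, positively homogeneous, Lipschitz function on $\RR^d$.

Fix an integer $M$. Every $y\in\ZZ^d$ of large norm is within distance $dk$ of a point $kx$, where $k=\lfloor\|y\|/M\rfloor$ and $x$ belongs to a finite subset of $\ZZ^d$ depending only on $M$. By \eqref{eq:lip},
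\[
\limsup_{\|y\|\to\infty}\frac{|\rho^*(0,y)-g(y)|}{\|y\|}\le\frac CM.
\]
Letting $M\to\infty$ shows that $\rho(0,y)=g(y)+o(\|y\|)$ for $y\in\cC$, on the event $0\in\cC$. The theorem follows from item 3 of Theorem~\ref{t:metric}, with $\cB=\{g\le1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rate}]
By the symmetries of the lattice, $\rho(x,y)$ depends only on $y-x$. We write it as $\rho(y-x)$, and note that $\rho(-x)=\rho(x)$. Hence $g(x)=\lim_k\rho(kx)/k$ extends to a norm, and $g\le\rho$. Let $n=\|x\|\ge1$ and $\delta_n=C_2\sqrt n(\log(n+2))^{C_2}$, with $C_2$ large. We claim that
\begin{equation}\label{eq:half}
2\rho(x)\le\rho(2x)+C\delta_n.
\end{equation}
Iterating this and letting the number of steps tend to infinity gives
\[
\rho(x)\le g(x)+C\sum_{j\ge0}2^{-j}\delta_{2^jn}\le g(x)+C\delta_n.
\]
Together with item 3 of Theorem~\ref{t:metric}, this proves the theorem.

To prove \eqref{eq:half}, we may assume that $n$ is large, so that $\delta_n\le n$. Let $\ell=(\log n)^{2/\kappa}$ and $n'=\ell^2n$. By Propositions \ref{p:good} and \ref{p:conc}, \eqref{eq:rho} and a union bound, there is a configuration $\Pi$ satisfying $\cG(0,\ell)$ in which
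\begin{equation}\label{eq:unif}
|\tau_s(z,z')-\rho(z'-z)|<\delta_n\qquad\text{for all }z,z'\in B(0,n')\text{ and all integers }s\in[0,n'].
\end{equation}
In this configuration, take an infection path from $0$ to $2x$ within $[0,\rho(2x)+\delta_n]$. Let $(z_0,t_0),\dots,(z_k,t_k)$ be the endpoints of its pieces. Since $t_k\le Cn$, property (G3) gives $z_i\in B(0,n')$, and (G4) gives $\|z_i-z_{i-1}\|\le\delta_n$. For $i\le j$, the part of the path between $t_i$ and $t_j$ is an infection path. So \eqref{eq:unif} with $s=\lfloor t_i\rfloor$ gives
\begin{equation}\label{eq:piece}
\rho(z_j-z_i)\le t_j-t_i+1+\delta_n.
\end{equation}

Let $f:[0,k]\to\RR^d$ be the piecewise linear curve with $f(i)=z_i$, and apply Lemma~\ref{l:HR} to $f'$. We obtain $0=\theta_0\le\dots\le\theta_{d+1}=k$ such that the increments $f(\theta_q)-f(\theta_{q-1})$ have the same sum over even $q$ as over odd $q$. The total is $2x$, so each sum equals $x$. Replacing $\theta_q$ by $i_q=\lfloor\theta_q\rfloor$ changes each sum by at most $C\delta_n$. The triangle inequality, the bound $\rho\le C\|\cdot\|$ and \eqref{eq:piece} now give
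\[
2\rho(x)\le\sum_{q=1}^{d+1}\rho(z_{i_q}-z_{i_{q-1}})+C\delta_n\le t_k-t_0+C\delta_n\le\rho(2x)+C\delta_n.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: Standard results}

\begin{lemma}\label{l:rw}
Assume \eqref{eq:ass}, and let $(X_s)$ be the random walk started at $x$. For all $y\in V$, $t>0$ and $u\ge1$:
\begin{enumerate}
\item $p_t(x,y)\le Ct^{-1/2}$;
\item $p_t(x,x)\ge c(1+t)^{-D}$;
\item the probability that $\sup_{s\le t}\dist(x,X_s)\ge u\sqrt{1+t}$ is at most $C(1+t)^{D+1}e^{-cu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1 we use Nash's argument. Let $f=p_t(x,\cdot)$, $M=\max f$ and $\phi(t)=p_{2t}(x,x)=\|f\|_2^2\le M$. The set $\{f\ge M/2\}$ has at most $C/M$ vertices. As $G$ is infinite and connected, a path with at most $C/M$ edges joins a maximizer of $f$ to a vertex where $f<M/2$. So the Dirichlet energy of $f$ is at least $cM^3$, which gives $\phi'\le-c\phi^3$ and $\phi(t)\le Ct^{-1/2}$. Finally, $p_{2t}(x,y)^2\le p_{2t}(x,x)p_{2t}(y,y)$.

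For item 2, the walk lies in $B=B(x,2t+1)$ at time $t$ with probability at least $\frac12$. By the Cauchy--Schwarz inequality, $p_{2t}(x,x)\ge1/(4\mu(B))$.

For item 3, the number of jumps up to time $t$ exceeds $k=\lceil u(1+t)\rceil$ with probability at most $Ce^{-cu}$. By the Carne--Varopoulos bound \cite{Ca}, the jump chain is at $y$ after $j$ steps with probability at most $2\sqrt{\mu_y/\mu_x}\exp\{-\dist(x,y)^2/2j\}$. Summing over $j\le k$ and over $y\in B(x,k)$ with $\dist(x,y)\ge u\sqrt{1+t}$ gives at most $Ck^{D+1}e^{-u/4}$.
\end{proof}

\begin{lemma}[Azuma's inequality with exceptions]\label{l:azuma}
Let $(M_k)_{0\le k\le N}$ be a martingale with values in $[0,N]$. Suppose that $\PP[|M_k-M_{k-1}|>b]\le p$ for all $k$. Then, for $v>0$,
\[
\PP[|M_N-M_0|\ge v+1]\le2\exp\{-v^2/(8Nb^2)\}+2N^2p.
\]
\end{lemma}

\begin{proof}
Let $\xi_k=M_k-M_{k-1}$, and let $\xi_k'$ be $\xi_k\mathbf 1_{\{|\xi_k|\le b\}}$ minus its conditional mean given the past. Then $|\xi_k'|\le2b$ and $\EE|\xi_k-\xi_k'|\le2Np$. Apply Azuma's inequality to $\sum_k\xi_k'$ and Markov's inequality to $\sum_k|\xi_k-\xi_k'|$.
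\end{proof}

\begin{lemma}[Hobby--Rice \cite{HR}]\label{l:HR}
If $h:[0,k]\to\RR^d$ is integrable, there are $0=\theta_0\le\theta_1\le\dots\le\theta_{d+1}=k$ such that $\sum_{q=1}^{d+1}(-1)^q\int_{\theta_{q-1}}^{\theta_q}h=0$.
\end{lemma}

\begin{lemma}\label{l:chem}
Consider supercritical bond percolation on $\ZZ^d$, $d\ge2$. With constants depending on $d$ and the percolation parameter,
\[
\PP[\|x^*-x\|\ge r]+\PP[\dist(x^*,y^*)\ge r]\le Ce^{-cr}\qquad\text{for all }r\ge C\|x-y\|.
\]
\end{lemma}

\begin{proof}
The bound on $\|x^*-x\|$ is classical; see for instance \cite{GM}. By \cite[Theorem 1.1]{AP}, the probability that $v$ and $v'$ are connected with $\dist(v,v')>C\|v-v'\|$ is at most $Ce^{-c\|v-v'\|}$. Take $s\ge\max\{1,\|x-y\|\}$ and a vertex $z$ with $\|z-x\|=\lceil10s\rceil$. Outside an event of probability $Ce^{-cs}$, the points $x^*,y^*,z^*$ are within distance $s$ of $x,y,z$ respectively. A union bound over their positions then gives $\dist(x^*,z^*)+\dist(z^*,y^*)\le Cs$, again outside an event of probability $Ce^{-cs}$.
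\end{proof}

\end{document}
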